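\documentclass[twocolumn,aps,floatfix]{revtex4}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[T1]{fontenc}

\begin{document}
\title{Ferromagnetism of a repulsive two-component Fermi gas at arbitrary temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a uniform binary fermionic mixture with hard-sphere repulsion between the components is ferromagnetic at every temperature once $k_Fa$ exceeds a universal constant. The proof applies to the exact many-body Hamiltonian. For a large trapped cloud, in the local density approximation, it places the repulsion at which the center becomes half polarized between two constant multiples of $[E(T)/E(0)]^{1/2}$, where $E(T)$ is the energy of the ideal gas. Well above this scale, two initially separated clouds are shown to retain large spin domains at all times.
\end{abstract}

\maketitle

Stoner proposed in 1933 that mobile fermions magnetize when the repulsion between opposite spins costs more than the kinetic energy needed to polarize them \cite{Stoner33}. His argument is a mean-field one, and it puts the transition at $k_Fa\sim1$, with $k_F$ the Fermi wave number and $a$ the scattering length. No small parameter is available there. Particles can also avoid each other through short-range correlations, and for this reason the very existence of the transition has been questioned \cite{Zhai09}.

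Experiments with cold atoms address this problem directly \cite{Jo09,Sanner12,Valtolina17}, although the formation of molecules limits the observation time. In Ref.~\cite{Valtolina17} two spin components of $^6$Li were loaded on opposite sides of a barrier, which was then removed. Above a critical repulsion the clouds did not mix for a considerable time, and this critical value grew with temperature.

Ryszkiewicz, Brewczyk, and Karpiuk reproduced this growth in time-dependent Hartree-Fock simulations of $48$ atoms \cite{Ryszkiewicz20}. They described it by the estimate $(k_Fa)_{cr}=E(T)/E(0)$, where $E(T)$ is the energy of the trapped ideal gas, and later treated large samples with a density functional \cite{Ryszkiewicz21}. The uniform gas has been studied by perturbation theory \cite{Duine05,Pera22}, by resummation at nonzero temperature \cite{He16}, and by fixed-node Monte Carlo calculations, which give $(k_Fa)_{cr}\simeq0.82$ for hard spheres at $T=0$ \cite{Pilati10}. None of these methods has a bound on its error at strong repulsion.

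Rigorous results for fermions concern the dilute gas \cite{Seiringer06,Giacomelli25} or lattice models \cite{Tasaki98,Freericks02}. In the continuum, a classical mixture with a hard core between unlike particles, the Widom-Rowlinson model \cite{Widom70}, was proved to demix by Ruelle \cite{Ruelle71}, who adapted the contour argument of Peierls \cite{Peierls36}. Cassandro and Picco \cite{Cassandro01} and Ioffe \cite{Ioffe02} extended this to quantum particles with Boltzmann statistics, for which the path integral is positive. Quantum Peierls arguments have also been developed for gapless lattice magnets \cite{Yin26}. We are not aware of a proof for the continuum Fermi gas. Here we give one, valid at all temperatures. We keep Ruelle's idea of reversing a domain and filling its wall with atoms, but we bound the probability of a wall by free-energy inequalities that do not depend on the fermionic signs.

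We consider the hard-sphere model of Ref.~\cite{Pilati10}, in units $\hbar=2m=k_B=1$. Atoms of spin $+$ and $-$ are described by the grand canonical Hamiltonian
\begin{equation}
K=\sum_i\left[-\nabla_i^2+V({\bf r}_i)-\mu\right],
\label{K}
\end{equation}
and the wave function vanishes whenever two atoms of opposite spins are closer than $a$. Atoms of equal spin do not interact. The kinetic energy is always understood as $\int|\nabla\Psi|^2$. We call a density matrix $\Gamma$ admissible if it has finite energy and its eigenfunctions obey the hard-sphere and boundary conditions. The Gibbs state minimizes
\begin{equation}
\Omega[\Gamma]={\rm Tr}\,K\Gamma+T\,{\rm Tr}\,\Gamma\ln\Gamma
\end{equation}
among admissible states, and the minimum is denoted by $\Omega_0$. Below, $C$ and $c$ stand for positive numbers that are independent of all physical parameters and may change from line to line. The relation $A\asymp B$ means $cB\le A\le CB$.

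Our first result concerns the uniform gas, $V=0$, in a large cubic box with hard walls. Let $P(\mu,h)$ be its pressure in the thermodynamic limit \cite{Ruelle69} at chemical potentials $\mu\pm h$. This function is convex, and even in $h$. The density $\rho=\partial_\mu P$ and the spontaneous magnetization $M=\partial_hP$ are its right derivatives at $h=0$. The polarization $\zeta=M/\rho$ lies between $0$ and $1$, and $\zeta>0$ means that two oppositely magnetized phases coexist. With $k_F=(3\pi^2\rho)^{1/3}$ we prove that
\begin{equation}
1-\frac{C}{(k_Fa)^{3}}\le\zeta\le C\,(k_Fa)^{1/2}
\quad\mbox{for all } T\ge0 .
\label{main}
\end{equation}
Thus a single value of $k_Fa$ suffices for ferromagnetism from the ground state up to the classical regime. At $T=0$ and $k_Fa\ge C$ we obtain exact saturation, $\zeta=1$.

The second result concerns $N$ atoms in a harmonic trap with geometric mean frequency $\omega$. Here we use the convention of Refs.~\cite{Valtolina17,Ryszkiewicz20}, $k_F^2=T_F=(3N)^{1/3}\omega$. For a large cloud in equilibrium we adopt the local density approximation, with the exact equation of state. We show that the polarization at the trap center obeys Eq.~(\ref{main}) with $k_Fa$ replaced by
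\begin{equation}
\kappa=k_Fa\,\sqrt{E(0)/E(T)} .
\end{equation}
If $(k_Fa)_{cr}$ is the repulsion at which this polarization first reaches $1/2$, it follows that
\begin{equation}
c\,\sqrt{\frac{E(T)}{E(0)}}\le(k_Fa)_{cr}\le C\,\sqrt{\frac{E(T)}{E(0)}}
\label{line}
\end{equation}
at all temperatures. The upper bound also holds for the onset of a nonzero polarization.

The third result is dynamical and involves no local density approximation. The two components start as ideal gases, with the same $\mu$ and $T$, on the two sides of a central hard barrier of fixed width not less than $a$. The barrier is removed and the state evolves under the Hamiltonian (\ref{K}). To describe domains we divide space into cubic cells of side $\ell=a/4$. Two cells touch if they have a common point. Since $2\sqrt3\,\ell<a$, opposite spins never occur in the same cell or in touching cells. Each cell $j$ therefore has a label $\sigma_j$, equal to $\pm1$ if it holds atoms of spin $\pm$ and to $0$ if it is empty. We prove that, for any displacement ${\bf d}$ of the cell lattice,
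\begin{equation}
\liminf_{N\to\infty}\ \inf_{t}\ \overline{\langle\sigma_j\sigma_{j+{\bf d}}\rangle_t}
\ \ge\ 1-\frac{C}{\kappa}\left(1+\frac{|{\bf d}|}{a}\right).
\label{dyn}
\end{equation}
The bar is the average over the cells in the core of the cloud, $V\le\max(\mu,T)/2$. The limit is taken by letting $\omega\to0$ at fixed $\mu$, $T$, $a$, and trap anisotropy. For $\kappa\gg1$ the spins thus stay aligned over distances of order $\kappa a$, far beyond the range of the interaction, however long one waits.

To derive these results we begin with a few properties of the one-component ideal gas. We take $T>0$, since every finite-volume inequality below passes to the limit $T\to0$ for $\mu>0$. The degenerate and classical regimes are covered together by the scales
\begin{eqnarray}
&&\epsilon=\max(\mu,T),\qquad \xi=\min(1,e^{\mu/T}),\nonumber\\
&&n=\xi\,\epsilon^{3/2},\qquad x=n^{1/3}a .
\end{eqnarray}
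Note that $\epsilon a^2\ge x^2$. A shift of $\mu$ by at most $\epsilon/2$ changes these scales by bounded factors. A level of energy $y\ge0$ contributes $g(y)=T\ln[1+e^{(\mu-y)/T}]$ to $T\ln Z$, where $Z$ is the partition function. Checking the cases $\mu\le T$ and $\mu>T$ separately gives
\begin{equation}
g(y)\le C\xi\epsilon\,e^{-y/\epsilon},\qquad
g(y)\ge c\,\xi\epsilon\ \ \mbox{for } y\le\epsilon/2 .
\label{g}
\end{equation}
Hence the ideal pressure satisfies $P_0\asymp\epsilon n$. In three dimensions both $P_0(\mu)$ and $P_0'(\mu)$ are positive and convex, so difference quotients give $P_0'\le Cn$ and $P_0''\le Cn/\epsilon$. If $\mu$ is lowered by
\begin{equation}
\nu=\max(\mu,0)+\tau T\le(1+\tau)\,\epsilon ,\qquad\tau>0,
\label{nu}
\end{equation}
then $g(y)\le e^{-\tau}\xi\epsilon\,e^{-y/\epsilon}$, with the original $\xi$ and $\epsilon$.

Let $W^D(b)$ and $W^N(b)$ be the values of $T\ln Z$ in a cube of side $b$ with Dirichlet and Neumann walls. They are lower and upper Riemann sums for $b^3P_0$, and they differ only by the modes with a vanishing momentum component. By Eq.~(\ref{g}),
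\begin{equation}
W^D\le b^3P_0\le W^N\le W^D+C\xi\epsilon\,(1+b^2\epsilon).
\label{cube}
\end{equation}

For the interacting gas, keeping only one component or dropping the hard core gives $P_0\le P(\mu,0)\le2P_0$. By convexity,
\begin{equation}
\frac{P_0(\mu)-2P_0(\mu-\nu)}{\nu}\le\rho\le\frac{2P_0(\mu+\epsilon/2)}{\epsilon/2}.
\end{equation}
Taking for $\tau$ a large number we find $\rho\asymp n$. In the uniform gas, therefore, $x\asymp k_Fa$.

We shall need three inequalities for $\Omega$. The first gives the cost of favoring a chosen set of configurations. Let $\Gamma$ be a Gibbs state, with averages $\langle\cdot\rangle$. Let $0\le\chi\le1$ be a symmetric Lipschitz function of the positions and spins, and put $p=\langle\chi^2\rangle>0$. Then $\Gamma_\chi=\chi\Gamma\chi/p$ obeys
\begin{equation}
\Omega[\Gamma_\chi]\le\Omega[\Gamma]+T\ln\frac1p+\frac{\langle|\nabla\chi|^2\rangle}{p},
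\label{weight}
\end{equation}
where the gradient includes all coordinates. To see this, introduce $\tilde\Gamma=\Gamma^{1/2}\chi^2\Gamma^{1/2}/p$. It has the same nonzero eigenvalues as $\Gamma_\chi$, and so the same entropy. For an eigenfunction $\Psi$ of $K$ with eigenvalue ${\cal E}$, integration by parts gives the standard identity \cite{Agmon82}
\begin{equation}
\langle\chi\Psi|K|\chi\Psi\rangle={\cal E}\,\|\chi\Psi\|^2+\int|\nabla\chi|^2|\Psi|^2 .
\end{equation}
Summing with the Gibbs weights yields $\Omega[\Gamma_\chi]=\Omega[\tilde\Gamma]+\langle|\nabla\chi|^2\rangle/p$. Finally, $\tilde\Gamma\le\Gamma/p$ and the logarithm is operator monotone. Hence $\Omega[\tilde\Gamma]-\Omega[\Gamma]=T\,{\rm Tr}\,\tilde\Gamma(\ln\tilde\Gamma-\ln\Gamma)\le T\ln(1/p)$, which proves Eq.~(\ref{weight}).

The second inequality is the localization in Fock space \cite{Hainzl09,Lewin11}. We send every atom through a beam splitter, $\phi\mapsto(\phi\cos\theta,\phi\sin\theta)$, whose angle $\theta_\pm({\bf r})$ depends on spin and is Lipschitz in position. This maps the Fock space isometrically into the product of two copies of itself. Let $\Gamma_1$ and $\Gamma_2$ be the reduced states of the two outputs for an admissible input $\Gamma'$. The positions in each output are a random subset of the input positions, so both outputs are admissible. The particle numbers add up and the entropy is subadditive. Moreover, $|\nabla(\phi\cos\theta)|^2+|\nabla(\phi\sin\theta)|^2=|\nabla\phi|^2+|\nabla\theta|^2|\phi|^2$. Therefore
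\begin{equation}
\Omega[\Gamma_1]+\Omega[\Gamma_2]\le\Omega[\Gamma']+{\rm Tr}\,\Gamma'\sum_i|\nabla\theta({\bf r}_i)|^2 .
\label{split}
\end{equation}

The third inequality follows by allowing the wave function to jump at the cell faces, and by keeping only the constraint that no cell holds both spins. The cells then decouple. Let $K_j$ be the ideal Neumann Hamiltonian of cell $j$, with $V$ replaced by its minimum in that cell. For functions $\varphi_j$ of the numbers of atoms in cell $j$ and any admissible $\Gamma'$, the Gibbs variational principle gives
\begin{equation}
\sum_j{\rm Tr}\,\Gamma'\varphi_j\le\Omega[\Gamma']+T\sum_j\ln{\rm Tr}_j\,e^{(\varphi_j-K_j)/T}.
\label{cells}
\end{equation}
Here ${\rm Tr}_j$ runs over the states of the cell with at most one component present.

We now prove the lower bound in Eq.~(\ref{main}). Since $\zeta\ge0$, we may assume that $x$ exceeds a large constant. We take a box made of whole cells and forbid spin $-$ atoms within the distance $a$ of its walls. This does not change the limiting pressure, because the partition function lies between those of two ordinary boxes whose sides differ by $2a$. The cells outside the box are given the label $+1$, so touching cells still never have opposite labels. We show that spin $-$ atoms are then rare everywhere, however large the box is.

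We first define the domain walls, which are thick contours in the sense of Ref.~\cite{Pirogov75}. Distances between cells are counted in steps between touching cells. In a given configuration, link two empty cells if they are at most $11$ steps apart, and let $\gamma$ be one of the resulting clusters. The set $\bar\gamma$ of cells within $5$ steps of $\gamma$ is connected and contains no other empty cell.

To a step $j\to j'$ assign the increment $\sigma_{j'}-\sigma_j$ if $j$ or $j'$ belongs to $\gamma$, and zero otherwise. Around three mutually touching cells these increments add up to zero. Indeed, either none of the three is in $\gamma$, or all three are in $\bar\gamma$, where every increment equals $\sigma_{j'}-\sigma_j$. Any closed path decomposes into such triangles, so the increments are the differences of a function $s_j$. We normalize it by $s=\sigma$ on $\bar\gamma$. This function vanishes on $\gamma$ and equals $\pm1$ elsewhere. It never has opposite signs on touching cells, and it is constant outside the box.

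The increments of all the clusters add up to those of $\sigma$. If $\sigma_o=-1$ for some cell $o$, then $\sigma$ increases from $o$ to the outside, and so does $s$ for at least one cluster. For that cluster $s_o=-1$, and $s=+1$ outside the box. We call such a function $s$ a contour around $o$. Its size $k$ is the number of cells in $\gamma$, and we say that it occurs if $\sigma=s$ on $\bar\gamma$.

There are at most $C^k$ contours of size $k$ around $o$. Indeed, $o$ lies in the smallest rectangular block containing $\gamma$, so $\gamma$ has a cell within $11k$ steps of $o$. The number of linked clusters of size $k$ containing a given cell grows at most exponentially. Given $\gamma$, the function $s$ is fixed by its signs on the at most $26k$ cells touching $\gamma$.

Let $q$ be the largest of the probabilities ${\rm Prob}(\sigma_j=-1)$ in the Gibbs state, and let $o$ be a cell where it is attained. Define $w=e^{-2D/a}$, where $D$ is the distance from the center of $o$ to the nearest spin $-$ atom, with $w=0$ if there is none. Put $u=\langle w\rangle$. When $\sigma_o=-1$ we have $w>1/2$. On the other hand, $u$ is bounded by summing over the cell that holds the nearest atom. Thus
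\begin{equation}
0<q/2\le u\le Cq .
\label{uq}
\end{equation}

Now fix a contour $s$ of size $k$. Let $A_\pm$ be the union of those cells of $\bar\gamma$ in which $s\ne\pm1$. If the contour occurs, $A_\pm$ holds no atom of spin $\pm$. Let $d_\pm({\bf r})$ be the maximum-norm distance from ${\bf r}$ to the complement of $A_\pm$. With $\delta=\ell/8$, put
\begin{equation}
f_\pm=\min(1,d_\pm^2/\delta^2),\qquad F=\sum_if({\bf r}_i),
\end{equation}
where each atom uses the function $f_\pm$ of its own spin. Then $F=0$ whenever the contour occurs, and $|\nabla F|^2\le4F/\delta^2$.

We apply Eq.~(\ref{weight}) with $\chi^2=we^{-F}$ and write $p=ue^{-I}$. Our aim is to show that $I$ is large. In the state $\Gamma_\chi$ one has $\langle e^F\rangle_\chi=e^I$, so Jensen's inequality gives $\langle F\rangle_\chi\le I$. Since $|\nabla D|\le1$, we also have $|\nabla\chi|^2\le C\chi^2(1+F)/a^2$. Hence
\begin{equation}
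\Omega[\Gamma_\chi]\le\Omega_0+T\ln\frac1u+TI+\frac{C}{a^2}(1+I).
\label{step1}
\end{equation}

The state $\Gamma_\chi$ still contains some atoms that do not fit the contour. We remove them with a beam splitter. Let $\theta_\pm=0$ for $d_\pm\le\delta$, let $\theta_\pm=\pi/2$ for $d_\pm\ge2\delta$, and interpolate linearly in between. Then $\sin^2\theta\le f$ and $|\nabla\theta|^2\le Cf/a^2$. The output $\Gamma_2$ thus has at most $I$ atoms on average, all of them in the at most $11^3k$ cells of $\bar\gamma$. Comparing it with two ideal gases in these cells, with Neumann walls and chemical potential $\mu-\nu$, we get
\begin{equation}
\Omega[\Gamma_2]\ge-\nu I-Ck\,e^{-\tau}\epsilon x^3 .
\end{equation}
Equation (\ref{split}) now gives
\begin{equation}
\Omega[\Gamma_1]\le\Omega[\Gamma_\chi]+\left(\nu+\frac{C}{a^2}\right)I+Ck\,e^{-\tau}\epsilon x^3 .
\label{step2}
\end{equation}

Next we lower the free energy of $\Gamma_1$ by erasing the wall. Let $U_\pm$ be the set of points at maximum-norm distance less than $\ell/4$ from the cells with $s=\pm1$. The two sets are at least $\ell/2$ apart and cover all space outside $\gamma$. They miss the central cube of side $\ell/2$ in every cell of $\gamma$. In the state $\Gamma_1$ an atom of spin $\pm$ has $d_\pm<\ell/4$. It is therefore closer than $\ell/4$ either to a cell with $s=\pm1$ or to a cell outside $\bar\gamma$, and so all atoms lie in $U_+\cup U_-$. The cells outside $\bar\gamma$ are at least $5\ell$ away from $\gamma$. Hence an atom of spin $\pm$ within the distance $a=4\ell$ of $\gamma$ lies in $U_\pm$.

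We reverse the spins of all atoms in $U_-$. This is a one-particle unitary operation, and it leaves the kinetic energy unchanged because $U_+$ and $U_-$ are separated. Thus $\Omega$ is unchanged as well. Afterwards every atom within the distance $a$ of $\gamma$ has spin $+$.

The new state is admissible. Consider two atoms closer than $a$. If both are in $U_+$ or both are in $U_-$, their spins were equal and remain so. Otherwise the segment joining them crosses $\gamma$, and both now have spin $+$. The same reasoning, with one atom replaced by a point outside the box, shows that atoms near the walls of the box still have spin $+$.

We may now fill each of the $k$ empty central cubes with an ideal spin $+$ gas with Dirichlet walls. The state stays admissible. Each cube lowers $\Omega$ by $G=W^D(\ell/2)$, and $G\ge c\,\epsilon x^3$ for large $x$ by Eq.~(\ref{cube}). No admissible state lies below $\Omega_0$, so
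\begin{equation}
\Omega_0\le\Omega[\Gamma_1]-kG .
\label{step3}
\end{equation}

We fix the number $\tau$ so that the last term of Eq.~(\ref{step2}) is at most $kG/2$. The quantities $T$, $\nu$, and $a^{-2}$ are then all bounded by $C\epsilon$. Adding Eqs.~(\ref{step1}), (\ref{step2}), and (\ref{step3}), we arrive at
\begin{equation}
\frac{kG}{2}\le C\epsilon\,(1+I)+T\ln\frac1u .
\label{key}
\end{equation}
Suppose that $u\ge e^{-G/4T}$. Then Eq.~(\ref{key}) gives $I\ge c\,x^3k-1$ for every contour. The contribution to $\langle w\rangle$ from configurations in which a given contour occurs is at most $\langle we^{-F}\rangle=ue^{-I}$. Some contour occurs whenever $\sigma_o=-1$. Using Eq.~(\ref{uq}) we therefore find
\begin{equation}
\frac q2\le u\sum_{k\ge1}C^ke^{1-cx^3k}\le Cq\,e^{-cx^3},
\end{equation}
which is impossible for large $x$. Hence $u<e^{-G/4T}$, and
\begin{equation}
q\le2\,e^{-G/4T}
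\label{q}
\end{equation}
independently of the size of the box.

At $T\to0$ Eq.~(\ref{q}) says that the ground states contain no spin $-$ atom at all. Then $P(\mu,0)=P_0(\mu)$, while $P(\mu,h)\ge P_0(\mu+h)$. This proves $\zeta=1$.

At $T>0$ we still have to turn $q$ into a bound on the mean density $\rho_-$ of spin $-$ atoms. Put $\lambda=G/4$ and $W=W^N(\ell)$, and let $W_\lambda$ be the value of $W$ at the chemical potential $\mu+\lambda$. Concavity of the logarithm gives $W_\lambda\le e^{\lambda/T}W$. In Eq.~(\ref{cells}) we take $\varphi_j=\lambda N_j-W_\lambda$ if the cell holds $N_j>0$ atoms of spin $-$, and $\varphi_j=0$ otherwise. Each trace is then at most $e^{W/T}+1$. Since $\Omega_0\le0$, Eq.~(\ref{q}) leads to
\begin{equation}
\lambda\ell^3\rho_-\le qW_\lambda+W+T\ln2\le C\epsilon x^3,
\end{equation}
that is, $\rho_-\le C/a^3$.

The finite-volume pressure is convex in $h$, and its slope at $h=0$ is the total density minus $2\rho_-$. The total density tends to $\rho$ at every $\mu$ where $P(\mu,0)$ is differentiable. For such $\mu$ and $h>0$,
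\begin{equation}
P(\mu,h)-P(\mu,0)\ge h\,(\rho-C/a^3).
\end{equation}
The remaining values of $\mu$ are reached by a limit from the right. Thus $M\ge\rho-C/a^3$, which is the lower bound in Eq.~(\ref{main}).

For the upper bound we may assume that $x$ is small. Take the two-component ideal gas in a Dirichlet cube of side $b=\eta a/x^2$. The squared orbitals are bounded by $8/b^3$, so each density is everywhere at most $8P_0'\le Cn$. The components are independent. The probability that some pair of opposite spins is closer than $2a$ is therefore at most $Cn^2a^3b^3=C\eta^3$, and we fix $\eta$ to make it less than $1/2$.

Let $\chi$ rise linearly from $0$ to $1$ as the smallest distance between opposite spins grows from $a$ to $2a$, with $\chi=1$ if a component is absent. The state $\Gamma_\chi$ obeys the hard-sphere condition, and Eq.~(\ref{weight}) applies to it with $p\ge1/2$ and $\langle|\nabla\chi|^2\rangle\le1/a^2$. Filling space with such cubes, separated by corridors of width $a$, we obtain
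\begin{eqnarray}
P(\mu,0)&\ge&\frac{2W^D(b)-T\ln2-2/a^2}{(b+a)^3}\nonumber\\
&\ge&2P_0-Cx\,\epsilon n .
\end{eqnarray}
The second line uses Eq.~(\ref{cube}), $nb^3=\eta^3/x^3$, and $\epsilon a^2\ge x^2$. On the other hand, dropping the hard core gives $P(\mu,h)\le P_0(\mu+h)+P_0(\mu-h)\le2P_0+Cnh^2/\epsilon$ for $0<h\le\epsilon/2$. By convexity, $Mh\le Cnh^2/\epsilon+Cx\epsilon n$. The choice $h=\epsilon\sqrt x/2$ yields $M\le Cn\sqrt x$ and completes the proof of Eq.~(\ref{main}).

We turn to the trap, where $\epsilon$, $\xi$, $n$, and $x$ now refer to the center. Since $\rho\asymp n$ at every chemical potential, the local density is at least $cn$ in the core and at most $Cne^{-V/\epsilon}$ everywhere. Integration gives $N\asymp n\,\epsilon^{3/2}/\omega^3$, or $T_F^3\asymp\xi\epsilon^3$. For $\mu\ge0$ this means $T_F\asymp\epsilon\ge T$, and for $\mu<0$ it means $\epsilon=T\ge cT_F$. In both cases $\epsilon\asymp T+T_F$. The same relations hold for the ideal gas and for the separated initial state. The energy of the two-component ideal gas, at its own chemical potential, is $6\int P_0(\mu-V)\,d^3r\asymp N(T+T_F)$. Consequently
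\begin{equation}
x\asymp\frac{T_F\,a}{\sqrt\epsilon}\asymp\frac{k_Fa}{\sqrt{1+T/T_F}}\asymp\kappa ,
\label{xkappa}
\end{equation}
and Eq.~(\ref{line}) follows from Eq.~(\ref{main}).

It remains to prove Eq.~(\ref{dyn}), for which we may assume $x\ge1$. The evolution conserves the energy, the number of atoms, and the entropy, so $\Omega[\Gamma(t)]=\Omega[\Gamma(0)]$. Let $W_j$ be $W^N(\ell)$ at the largest value of $\mu-V$ in cell $j$. Let $W_j'$ be $W^D(\ell)$ at the smallest value, with $W_j'=0$ for the cells that meet the barrier. Inserting Dirichlet walls in the two initial clouds shows that $\Omega[\Gamma(0)]\le-\sum_jW_j'$.

We apply Eq.~(\ref{cells}) to $\Gamma(t)$, with $\varphi_j=W_j$ for an empty cell and $\varphi_j=0$ otherwise. With $Z_j=e^{W_j/T}\ge1$, the trace equals $Z_j+2(Z_j-1)$. This is at most $\min(3Z_j,Z_j^3)$, so $T$ times its logarithm is at most $W_j+2\sqrt{TW_j}$. The probabilities $e_j(t)$ that the cells are empty therefore obey
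\begin{equation}
\sum_jW_j\,e_j(t)\le\sum_j\left(W_j-W_j'+2\sqrt{TW_j}\right)
\label{empty}
\end{equation}
for all times and any number of atoms.

Let ${\cal N}\asymp\epsilon^{3/2}/(\omega a)^3$ be the number of cells in the core. As $\omega\to0$ the sums become integrals. The barrier and the variation of $V$ within a cell then contribute $o({\cal N})$. We use Eqs.~(\ref{g}) and (\ref{cube}), in which the trap adds the factor $e^{-V/\epsilon}$ to the bound on $g$. The right-hand side of Eq.~(\ref{empty}) is then at most $C\epsilon(x^2+x^{3/2}){\cal N}+o({\cal N})$. In the core $W_j\ge c\,\epsilon x^3$, so
\begin{equation}
\overline{e_j(t)}\le C/x+o(1)
\end{equation}
uniformly in time. The cells $j$ and $j+{\bf d}$ are joined by a chain of at most $1+|{\bf d}|/\ell$ touching cells. If none of them is empty, then $\sigma_j\sigma_{j+{\bf d}}=1$. Hence $\langle\sigma_j\sigma_{j+{\bf d}}\rangle_t\ge1-2\sum_{j'}e_{j'}(t)$, with the sum taken along the chain. A fixed translation changes the core by only $o({\cal N})$ cells, so averaging over $j$ and using Eq.~(\ref{xkappa}) proves Eq.~(\ref{dyn}).

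One may wonder why the temperature drops out of Eq.~(\ref{main}). Opposite domains must keep a gap of width $a$, so a piece of wall of area $a^2$ costs a free energy of order $P_0a^3$. Heating raises the pressure as fast as it raises the energy $\epsilon$ available to a fluctuation, and the ratio of the two stays of order $\rho a^3$. The growth in Eq.~(\ref{line}) comes from the expansion of the cloud, whose radius scales as $\sqrt{E(T)}$. For hard spheres, therefore, the rule $(k_Fa)_{cr}=E(T)/E(0)$ cannot hold at all temperatures: for $T\gg T_F$ the critical repulsion grows as $T^{1/2}$ rather than as $T$. This does not conflict with the agreement found in Ref.~\cite{Ryszkiewicz20} in the degenerate regime.

The results have several limitations. We have not evaluated the constants, and the contour argument would give a threshold far above $k_Fa\simeq1$, so it does not replace numerical estimates of the transition point. At such repulsion hard spheres differ from the metastable branch of a Feshbach resonance, and the broken symmetry is the exchange of the two components rather than a spin rotation. At weak repulsion we show that $\zeta$ is small, not that it vanishes. Finally, Eq.~(\ref{dyn}) controls the size of the domains but not their positions, and so it does not determine the spin-dipole frequency.

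In summary, we have proved that the two-component Fermi gas with hard-sphere repulsion between opposite spins has a ferromagnetic phase at every temperature, and that this phase is fully polarized at $T=0$ for strong enough repulsion. In a large harmonic trap the repulsion needed to polarize the center scales as $[E(T)/E(0)]^{1/2}$. Well above this scale, initially separated clouds keep spin domains much larger than the interaction range throughout the exact many-body evolution.

\end{document}
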